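\documentclass[a4paper,11pt,leqno]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\res}{res}

\title{Groups of vertex-conjugating automorphisms of a right-angled Artin group are abelian or large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

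\maketitle

\begin{abstract}
Let $H$ be the group of vertex-conjugating automorphisms of a right-angled Artin group. We prove that every non-abelian subgroup of $H$ contains a free group of rank two which is a retract of a finite-index subgroup of $H$. Thus every subgroup of $H$, finitely generated or not, is abelian or large. This applies to the McCool groups, and it shows that every subgroup of a loop braid group is virtually abelian or large.
\end{abstract}

\section{Introduction}

The \textit{right-angled Artin group} $G_\Gamma$ of a finite simplicial graph $\Gamma$ is generated by the vertices of $\Gamma$, with one commutation relation for each edge. The subgroups of these groups are very varied, but they obey a sharp dichotomy. Baudisch \cite{Ba} proved that two elements of $G_\Gamma$ commute or generate a free group, and Antol\'in and Minasyan \cite{AM} proved that every non-abelian subgroup of $G_\Gamma$ maps onto the free group $F_2$. Recall that a group is \textit{large} if one of its finite-index subgroups maps onto $F_2$. This is much stronger than containing $F_2$. For instance, a large group is SQ-universal, has infinite virtual first Betti number, and does not have property (T).

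Less is known about the subgroups of $\Aut(G_\Gamma)$. By Servatius \cite{S} and Laurence \cite{L}, this group is generated by inversions, symmetries, transvections and partial conjugations. The classical Tits alternative for $\Out(G_\Gamma)$ was proved by Horbez \cite{Ho}, after work of Bestvina, Feighn and Handel \cite{BFH} and of Charney and Vogtmann \cite{CV}. It provides free subgroups, but no free quotients. Guirardel and Sale \cite{GS} gave conditions under which the whole group $\Out(G_\Gamma)$ is large. For pure braid groups, which are groups of automorphisms of free groups, Leininger and Margalit \cite{LM} proved the analogue of Baudisch's theorem by means of 3-manifold topology. In general one cannot expect free quotients, since $\mathrm{GL}_3(\Z)$ has property (T), and so does $\Aut(F_n)$ for large $n$ \cite{KKN}. We show that free quotients always exist virtually when transvections are left out.

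\begin{definition}
An automorphism of $G_\Gamma$ is vertex-conjugating if it preserves the conjugacy class of every vertex. We write $H(\Gamma)$ for the group of these automorphisms.
\end{definition}

The group $H(\Gamma)$ is also called the pure symmetric automorphism group of $G_\Gamma$. It is generated by the partial conjugations \cite{L}, and Toinet \cite{T} found a finite presentation for it. When $\Gamma$ has no edges, it is the group of basis-conjugating automorphisms presented by McCool \cite{Mc}, or pure loop braid group, and it contains the pure braid group. In general $H(\Gamma)$ is not a right-angled Artin group \cite{KP}.

A subgroup of a group is a \textit{virtual retract} if it is a retract of a finite-index subgroup. We prove the following theorem.

\begin{theorem}\label{main}
Let $\Gamma$ be a finite simplicial graph. Every non-abelian subgroup $\Lambda$ of $H(\Gamma)$ contains a free group of rank two which is a virtual retract of $H(\Gamma)$. In particular, $\Lambda$ is large.
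\end{theorem}

There is no finiteness assumption on $\Lambda$, and the homomorphism which makes $\Lambda$ large is defined on a finite-index subgroup of the whole of $H(\Gamma)$. The situation in $\Aut(F_n)$, $n\geq 3$, is the opposite: Hanany \cite{Han} has shown that every homomorphism from a finite-index subgroup of $\Aut(F_n)$ to $\Z$ kills the inner automorphisms in its domain.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Theorem \ref{main} also holds for the image of $H(\Gamma)$ in $\Out(G_\Gamma)$.
\item If $G_\Gamma$ has no transvections, then every subgroup of $\Aut(G_\Gamma)$ or of $\Out(G_\Gamma)$ is virtually abelian or large.
\item Every subgroup of a loop braid group is virtually abelian or large.
\end{enumerate}
\end{corollary}

The proof of Theorem \ref{main} is a descent in which the graph changes. The cyclic covers of $G_\Gamma$ along a vertex are again right-angled Artin groups, and a finite-index subgroup of $H(\Gamma)$ acts on each of them by vertex-conjugating automorphisms. We measure the image of $\Lambda$ by the depth of its commutator subgroup in the Andreadakis--Johnson filtration \cite{An}, which was studied for right-angled Artin groups by Wade \cite{W1}. We show that this depth can always be brought down to $2$, where a free quotient is visible directly. Two earlier ideas lie behind this. One is that higher linking invariants become linking numbers in branched covers (see Murasugi \cite{Mu}). The other is the use of cyclic covers to prove largeness (see Howie \cite{How}).

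The difficulty is that only a finite-index subgroup of $\Lambda$ acts on a cover by vertex-conjugating automorphisms. A commutator in $\Lambda$ becomes shallower in the cover, but it need not be a commutator in that subgroup. We show that, when the depth fails to drop, the leading terms satisfy constraints which cannot persist through a further cover. Section 2 sets up the leading terms and the covers, and Section 3 carries out the descent.

\section{Preliminaries}

Let $\Delta$ be a finite simplicial graph with vertex set $\V$. For $v\in\V$, we write $\lk(v)$ for the set of neighbours of $v$, and $\st(v)=\lk(v)\cup\{v\}$. We write $e_v:G_\Delta\to\Z$ for the exponent sum of $v$, and $\iota_g$ for the inner automorphism $h\mapsto ghg^{-1}$. In a group, $[a,b]=aba^{-1}b^{-1}$. In an algebra, $[P,Q]=PQ-QP=\ad(P)(Q)$.

A subset $Y$ of $\V$ is identified with the full subgraph it spans. Killing the vertices outside $Y$ gives a retraction $\pi_Y:G_\Delta\to G_Y$. Its kernel is invariant under $H(\Delta)$, so it induces a homomorphism $H(\Delta)\to H(Y)$. The centralizer of a vertex $x$ is $G_{\st(x)}$ \cite{S}. Hence, for $\varphi\in H(\Delta)$, there is a unique $w_x(\varphi)\in\ker\pi_{\st(x)}$ such that
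\[
\varphi(x)=w_x(\varphi)\,x\,w_x(\varphi)^{-1}.
\]
By uniqueness,
\begin{equation}\label{cocycle}
w_x(\varphi\psi)=\varphi(w_x(\psi))\,w_x(\varphi).
\end{equation}

\medskip

Let $A$ be the associative $\Q$-algebra with generators $X_v$ ($v\in\V$) and relations $X_uX_v=X_vX_u$ for adjacent $u$, $v$. It has a basis of \textit{monomials}, which are the words in the $X_v$ up to these commutations. It is graded by \textit{multidegrees} $\beta\in\mathbb{N}^{\V}$. We write $\eps_v$ for the multidegree of $X_v$, and we set $|\beta|=\sum_v\beta_v$ and $\supp\beta=\{v\mid\beta_v>0\}$. The \textit{support} of a non-zero multihomogeneous element is the support of its multidegree. Let $\widehat A$ be the completion of $A$ with respect to the total degree. The Magnus map $v\mapsto 1+X_v$ embeds $G_\Delta$ in the group of units of $\widehat A$ (see \cite{DK}, \cite{W2}). We identify $G_\Delta$ with its image.

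A \textit{weight at $v$} is a function $\lambda:\V\setminus\st(v)\to\Q$ which takes equal values on adjacent vertices. It defines a derivation $D_\lambda$ of $A$ by
\[
D_\lambda(X_y)=\lambda(y)[X_v,X_y]\quad(y\notin\st(v)),\qquad D_\lambda(X_y)=0\quad(y\in\st(v)).
\]

\begin{lemma}\label{twist}
Let $\lambda$ be a weight at $v$, and let $P\in A$ be non-zero and multihomogeneous. Then $D_\lambda(P)=0$ if and only if $\lambda$ vanishes on $\supp P\setminus\st(v)$.
\end{lemma}

\begin{proof}
The condition is clearly sufficient. Suppose that it fails. Call a letter $X_y$ \textit{outer} if $y\notin\st(v)$, and \textit{active} if moreover $\lambda(y)\neq0$. Every monomial of $P$ contains an active letter. For a word $M$ containing an active letter, let $r(M)$ be the number of outer letters to the right of the last active letter. Let $h(M)$ be the sum, over the occurrences of $X_v$, of the number of outer letters to the right of that occurrence. An active letter commutes with no inactive outer letter, and $X_v$ commutes with no outer letter. So $r$ and $h$ depend only on the monomial.

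Fix a word for each monomial $M$ of $P$. Let $M^{(t)}$ be obtained from it by inserting $X_v$ with exactly $t$ outer letters on its right. Then $h(M^{(t)})=h(M)+t$, and
\[
D_\lambda(M)=\sum_{t\geq1}\lambda_t\,\bigl(M^{(t)}-M^{(t-1)}\bigr),
\]
where $\lambda_t$ is the weight of the $t$-th outer letter from the right. Thus the term of $D_\lambda(M)$ with the least value of $h$ is a non-zero multiple of $M^+=M^{(r(M))}$. The monomial $M^+$ determines $M$: we have $r(M^+)=r(M)$, and $M$ is recovered by deleting any occurrence of $X_v$ with exactly that number of outer letters on its right. So if $M$ minimizes $h(M)+r(M)$ among the monomials of $P$, then $M^+$ has a non-zero coefficient in $D_\lambda(P)$.
\end{proof}

The weight $\lambda=1$ gives $D_\lambda=\ad(X_v)$. Hence, for $P$ non-zero and multihomogeneous,
\begin{equation}\label{central}
[P,X_v]=0\iff\supp P\subset\st(v).
\end{equation}

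\medskip

Each $\varphi\in H(\Delta)$ extends to a continuous automorphism of $\widehat A$, and $\varphi-1$ raises degrees. Let $J_j=J_j(\Delta)$ be the subgroup of those $\varphi$ for which $\varphi-1$ raises degrees by at least $j$. Then $J_1=H(\Delta)$ and $\bigcap_jJ_j=1$. For $\gamma\in J_j$, the part of $\gamma-1$ which raises degrees by exactly $j$ is a derivation $\tau_j(\gamma)$ of $A$. The map $\tau_j$ is an additive homomorphism with kernel $J_{j+1}$. We decompose
\[
\tau_j(\gamma)=\sum_{|\beta|=j}\tau_\beta(\gamma),
\]
where the derivation $\tau_\beta(\gamma)$ raises multidegrees by $\beta$. We call the $\tau_\beta(\gamma)$ the \textit{components} of $\tau_j(\gamma)$. The next lemma shows that only $\beta\in\mathbb{N}^{\V}$ can occur. We say that a derivation $E$ \textit{moves} a vertex $x$ if $E(X_x)\neq0$.

\begin{lemma}\label{components}
Let $\gamma\in J_j$. Then $w_x(\gamma)-1$ has no terms of degree less than $j$, for every $x\in\V$. Let $|\beta|=j$, $B=\supp\beta$ and $E=\tau_\beta(\gamma)$, and let $W_x$ be the part of $w_x(\gamma)$ of multidegree $\beta$.
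\begin{enumerate}
\item[(a)] $E(X_x)=[W_x,X_x]$, and $E$ moves $x$ if and only if $W_x\neq0$.
\item[(b)] If $j\geq2$ and $E\neq0$, then $B\not\subset\st(v)$ for every $v\in B$.
\item[(c)] If $E(X_v)=0$ and $E$ moves a vertex of $\st(v)$, then $B\subset\st(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=w_x(\gamma)$. Since $\pi_{\st(x)}(w)=1$, no monomial of $w-1$ has its support in $\st(x)$. By \eqref{central}, no non-zero multihomogeneous part of $w-1$ commutes with $X_x$. The first assertion and (a) now follow from $\gamma(X_x)-X_x=[w,X_x]w^{-1}$.

For (b), choose $x$ with $W_x\neq0$. As $j\geq2$, we have $e_v(w)=0$, so $\pi_{\st(v)}(w)\in G_{\lk(v)}$. Hence no monomial of $w$ with support in $\st(v)$ contains $X_v$.

For (c), if $x\in\st(v)$ and $E(X_v)=0$, then $E(X_x)$ commutes with $X_v$, and we apply \eqref{central}.
\end{proof}

For $y\notin\st(v)$, we define the \textit{linking number}
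\[
\ell_{v,y}(\varphi)=e_v(w_y(\varphi)).
\]
It can be computed from any element which conjugates $y$ to $\varphi(y)$. By \eqref{cocycle}, $\ell_{v,y}:H(\Delta)\to\Z$ is a homomorphism. Set $D_v(\varphi)=\tau_{\eps_v}(\varphi)$. This derivation sends $X_y$ to $\ell_{v,y}(\varphi)[X_v,X_y]$ for $y\notin\st(v)$, and kills the other generators. Let $x,y\notin\st(v)$ be adjacent. Applying $D_v(\varphi)$ to $[X_x,X_y]=0$ gives
\[
(\ell_{v,x}(\varphi)-\ell_{v,y}(\varphi))\,[[X_v,X_x],X_y]=0,
\]
so $\ell_{v,x}=\ell_{v,y}$ by \eqref{central}. Thus $D_v(\varphi)=D_\lambda$ for the weight $\lambda(y)=\ell_{v,y}(\varphi)$.

For $\varphi\in H(\Delta)$ and $\gamma\in J_j$, the operator identity $[\varphi,\gamma]-1=(\varphi\gamma-\gamma\varphi)\varphi^{-1}\gamma^{-1}$ shows that $[\varphi,\gamma]\in J_{j+1}$ and that
\begin{equation}\label{bracket}
\tau_\alpha([\varphi,\gamma])=\sum_{u\in\supp\alpha}\bigl[D_u(\varphi),\tau_{\alpha-\eps_u}(\gamma)\bigr]\qquad(|\alpha|=j+1).
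\end{equation}

\begin{lemma}\label{commute}
Let $E$ and $B$ be as in Lemma \ref{components}, with $E(X_v)=0$, and let $\lambda$ be a weight at $v$. Then $[D_\lambda,E]$ moves $x$ if and only if $E$ moves $x$ and $\lambda$ is not constant on $(B\cup\{x\})\setminus\st(v)$.
\end{lemma}

\begin{proof}
If $x\notin\st(v)$, then $[D_\lambda,E](X_x)=D_{\lambda-\lambda(x)}(E(X_x))$, and we apply Lemma \ref{twist}. If $x\in\st(v)$, then $[D_\lambda,E](X_x)=D_\lambda(E(X_x))$. By Lemma \ref{components}(c), either $E(X_x)=0$ or $B\cup\{x\}\subset\st(v)$, so both conditions fail.
\end{proof}

Let $H_v(\Delta)$ be the stabilizer of $v$ in $H(\Delta)$. By \eqref{cocycle}, the map
\[
n_v:H(\Delta)\to H_v(\Delta),\qquad n_v(\varphi)=\iota_{w_v(\varphi)}^{-1}\,\varphi,
\]
is a homomorphism. It satisfies
\begin{equation}\label{normal}
\ell_{v,y}\circ n_v=\ell_{v,y},\qquad \ell_{u,y}\circ n_v=\ell_{u,y}-\ell_{u,v}\quad(u\notin\st(v)).
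\end{equation}
It preserves each $J_j$. In the notation of Lemma \ref{components}, we set
\[
E^v=\tau_\beta(n_v(\gamma))=E-\ad(W_v).
\]
If $B\not\subset\st(v)$, then by \eqref{central} this is the only derivation of the form $E-\ad(P)$, with $P$ of multidegree $\beta$, which kills $X_v$. We write $M_v(E)$ for the set of vertices moved by $E^v$.

\medskip

We now turn to covers. Fix $v\in\V$ and $m\geq2$. The kernel of $e_v$ modulo $m$ is the right-angled Artin group of the graph $\Delta_m$ obtained by gluing $m$ copies of $\Delta$ along $\st(v)$ (see \cite{BKS}; this is also a direct Reidemeister--Schreier computation). Its vertices are
\[
s=v^m,\qquad y\in\lk(v),\qquad y_i=v^iyv^{-i}\quad(y\notin\st(v),\ 0\leq i<m).
\]
We call the $y_i$ the \textit{lifts} of $y$, and we read their indices modulo $m$. A vertex of $\lk(v)$ is its own unique lift. Note that $\lk(s)=\lk(v)$. A multidegree $\tilde\beta$ for $\Delta_m$ \textit{lies over} a multidegree $\beta$ for $\Delta$ with $\beta_v=0$ if $\tilde\beta_s=0$ and, for each $y\neq v$, the entries of $\tilde\beta$ at the lifts of $y$ add up to $\beta_y$.

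An element $\varphi$ of $H_v(\Delta)$ restricts to an automorphism of $G_{\Delta_m}$. Up to conjugacy in $G_{\Delta_m}$, it sends $y_i$ to $y_{i+\ell_{v,y}(\varphi)}$ and fixes the other vertices. Let $H_{v,m}(\Delta)$ be the finite-index subgroup of $H_v(\Delta)$ on which all the $\ell_{v,y}$ are divisible by $m$. Restriction gives a homomorphism
\[
\res:H_{v,m}(\Delta)\to H_s(\Delta_m).
\]

\begin{lemma}\label{linking}
Let $y,u\notin\st(v)$.
\begin{enumerate}
\item[(a)] For $\varphi\in H_{v,m}(\Delta)$, we have $\ell_{s,y_i}(\res\varphi)=\ell_{v,y}(\varphi)/m$ for all $i$.
\item[(b)] Let $m$ be prime, and let $\varphi\in H_v(\Delta)$ satisfy $\ell_{v,y}(\varphi)\not\equiv\ell_{v,u}(\varphi)\pmod m$. Then $\ell_{u_h,y_i}(\res(\varphi^m))=\ell_{u,y}(\varphi)$ for all $h$, $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $e_v=me_s$ on $G_{\Delta_m}$.

In (b), the vertices $y$ and $u$ are distinct and non-adjacent, so all these linking numbers are defined. Let $f(h,i)=\ell_{u_h,y_i}(\res(\varphi^m))$. The restrictions of $\iota_v$ and $\varphi$ commute with $\res(\varphi^m)$ and permute the conjugacy classes of the vertices of $\Delta_m$. Moreover $\res(\varphi^m)$ acts trivially on the abelianization, so replacing $y_i$ by a conjugate does not change the exponent sums of its conjugator. It follows that $f$ is invariant under translation by $(1,1)$ and by $(\ell_{v,u}(\varphi),\ell_{v,y}(\varphi))$. These vectors generate $(\Z/m\Z)^2$, so $f$ is constant. Finally $e_u=\sum_he_{u_h}$ on $G_{\Delta_m}$, so $\sum_hf(h,i)=\ell_{u,y}(\varphi^m)=m\,\ell_{u,y}(\varphi)$.
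\end{proof}

\begin{lemma}\label{lift}
Let $k\geq2$, $\gamma\in H_v(\Delta)\cap J_k$ and $|\beta|=k$. Suppose that $\tau_\beta(\gamma)$ moves a vertex $x\notin\st(v)$. For all sufficiently large $m$, the element $\tilde\gamma=\res\gamma$ lies in $J_j(\Delta_m)\setminus J_{j+1}(\Delta_m)$ for some $j\leq k-\beta_v$, and the following hold.
\begin{enumerate}
\item[(a)] If $j=k-\beta_v$, then there is a multidegree $\tilde\beta$ lying over $\beta-\beta_v\eps_v$ such that $\tau_{\tilde\beta}(\tilde\gamma)$ moves a lift of $x$.
\item[(b)] Every non-zero component $\tau_{\tilde\beta}(\tilde\gamma)$ of $\tau_j(\tilde\gamma)$ has $\tilde\beta_s=0$.
\item[(c)] If $|\tilde\beta|=j$ and $\supp\tilde\beta\not\subset\st(s)$, then some lift of $x$ is not moved by $\tau_{\tilde\beta}(\tilde\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
All linking numbers of $\gamma$ vanish, so $\tilde\gamma$ is defined. For the same reason, there is $R\geq0$ such that every $w_y(\gamma)$ is a word in the vertices of $\lk(v)$ and the elements $v^iuv^{-i}$ with $u\notin\st(v)$ and $|i|\leq R$. Let $m>2R+1$. For $y\notin\st(v)$, the element $\tilde\gamma(y_R)$ is then a word in $\lk(v)$ and the $u_i$ with $0\leq i\leq2R$. In particular it does not involve $s$.

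The inclusion $G_{\Delta_m}\to G_\Delta$ extends to the completed algebras, with
\[
X_{u_i}\mapsto(1+X_v)^iX_u(1+X_v)^{-i}.
\]
It sends $\tilde\gamma(x_R)-x_R$ to $v^R(\gamma(x)-x)v^{-R}$, which has a non-zero part of multidegree $\beta+\eps_x$. Since $\tilde\gamma(x_R)-x_R$ does not involve $X_s$, it must contain a monomial whose multidegree lies over $\beta-\beta_v\eps_v+\eps_x$. This gives the bound on $j$, and (a).

The automorphism $\iota_v$ commutes with $\gamma$. Hence $\tau_j(\tilde\gamma)$ commutes with the automorphism of the graded algebra which sends each $X_{u_i}$ to $X_{u_{i+1}}$ and fixes the other generators. Therefore, for every $i$, the element $\tau_j(\tilde\gamma)(X_{y_i})$ involves only vertices of $\lk(v)$ and vertices $u_h$ with $h$ within $R$ of $i$ modulo $m$. For $y\in\lk(v)$, the element $\gamma(y)$ commutes with $v$ and has exponent sum $0$ in $v$, so it lies in $G_{\lk(v)}$. Also $\tilde\gamma(s)=s$. This proves (b). For (c), take $u_h\in\supp\tilde\beta$ with $u\notin\st(v)$, and take $x_i$ with $i$ at distance more than $R$ from $h$ modulo $m$.
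\end{proof}

\section{Proof of the main theorem}

We shall deduce Theorem \ref{main} from the following statement.

\begin{theorem}\label{free}
Let $\Lambda$ be a non-abelian subgroup of $H(\Gamma)$. There are a finite-index subgroup $K$ of $H(\Gamma)$ and a homomorphism $f:K\to F_2$ such that $f(\Lambda\cap K)$ is non-abelian.
\end{theorem}

Fix $\Gamma$ and $\Lambda$. A \textit{model} is a homomorphism $\rho:K\to H(\Delta)$, where $K$ has finite index in $H(\Gamma)$ and $\Delta$ is a finite simplicial graph, such that
\begin{itemize}
\item the group $L=\rho(\Lambda\cap K)$ is non-abelian, and
\item $\Delta$ has an isolated vertex $o$ which is fixed by $\rho(K)$.
\end{itemize}
The \textit{depth} of the model is the largest $k$ such that $[L,L]\subset J_k(\Delta)$. It is finite and at least $2$. The second condition can always be arranged by adding a vertex to $\Delta$. This does not change the depth, and we do it without comment. In particular, models exist.

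\begin{lemma}\label{two}
If there is a model of depth $2$, then Theorem \ref{free} holds for $\Lambda$.
\end{lemma}

\begin{proof}
Take $\gamma\in[L,L]$ and $|\beta|=2$ with $E=\tau_\beta(\gamma)\neq0$. It suffices to find a homomorphism $H(\Delta)\to F_2$ which does not kill $\gamma$. By Lemma \ref{components}(b), $\supp\beta$ consists of two non-adjacent vertices $u$, $v$. Let $F=G_{\{u,v\}}\cong F_2$ and $\pi=\pi_{\{u,v\}}$. The partial conjugations of $F$ are inner, so each $\varphi\in H(\Delta)$ induces on $F$ the conjugation by a unique element $g(\varphi)$. The map $g$ is a homomorphism, and we are done if $g(\gamma)\neq1$.

Suppose that $g(\gamma)=1$. Then $E(X_u)=E(X_v)=0$. Let $x$ be moved by $E$. By Lemma \ref{components}(a), the map $p(\varphi)=\pi(w_x(\varphi))$ satisfies $p(\gamma)\neq1$. By \eqref{cocycle},
\[
p(\varphi\psi)=g(\varphi)\,p(\psi)\,g(\varphi)^{-1}\,p(\varphi).
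\]
So $\varphi\mapsto p(\varphi)^{-1}g(\varphi)$ is a homomorphism to $F$, and it does not kill $\gamma$.
\end{proof}

From now on, $k$ is the least depth of a model, and \textit{we assume that $k\geq3$}. We shall reach a contradiction. A model of depth $k$ is called \textit{minimal}. In a minimal model we use the following terms.
\begin{itemize}
\item A \textit{leading component} is a non-zero derivation $\tau_\beta(\gamma)$ with $\gamma\in[L,L]$ and $|\beta|=k$.
\item A vertex $v$ \textit{separates} $x$ from $y$ if $x,y\notin\st(v)$ and $\ell_{v,x}$, $\ell_{v,y}$ have different restrictions to $L$. In that case $x$ and $y$ are distinct and non-adjacent.
\item A vertex $v$ \textit{splits} a set $Y$ if it separates two vertices of $Y$.
\end{itemize}
Let $E=\tau_\beta(\gamma)\neq0$, where $\gamma\in L\cap J_{|\beta|}$ and $|\beta|\geq2$, and let $v\in\supp\beta$. Then
\begin{equation}\label{moved}
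M_v(E)\neq\emptyset\qquad\mbox{and}\qquad M_v(E)\cap\st(v)=\emptyset.
\end{equation}
Indeed, if $W_v=0$ then $E^v=E$. Otherwise $E^v(X_o)=-[W_v,X_o]\neq0$, because $\supp\beta$ has at least two elements. The second assertion follows from parts (b) and (c) of Lemma \ref{components}.

\begin{definition}
A flat pair in a minimal model is a pair $(E,c)$ of the following kind. The derivation $E=\tau_\beta(\gamma)$ is non-zero, with $\gamma\in L\cap J_{k-1}$ and $|\beta|=k-1$. The vertex $c$ lies outside $B=\supp\beta$, and $E(X_c)=0$. Moreover:
\begin{enumerate}
\item[(F1)] $[D_c(a),E]$ is a leading component for some $a\in L$;
\item[(F2)] no vertex $u\in B$ splits $B\cup M_u(E)$.
\end{enumerate}
\end{definition}

The next lemma describes what happens to a leading component in a cyclic cover.

\begin{lemma}\label{descent}
In a minimal model, let $E$ be a leading component of multidegree $\beta$. Let $B=\supp\beta$, $v\in B$ and $x\in M_v(E)$.
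\begin{enumerate}
\item[(1)] We have $\beta_v=1$, and $v$ splits $B\cup\{x\}$.
\item[(2)] Let $u,y\in B$. If $v$ separates $u$ from both $x$ and $y$, then $u$ does not separate $x$ from $y$.
\item[(3)] There is a minimal model with a flat pair $(\tilde E,s)$ such that the support $\tilde B$ of the multidegree of $\tilde E$ has the following properties.
\begin{enumerate}
\item[(i)] If $v$ does not split $B$, then $s$ does not split $\tilde B$.
\item[(ii)] Suppose that, for some $u\in B$, the vertex $v$ separates $x$ from $u$ and the vertex $u$ separates $x$ from $v$. Then some vertex of $\tilde B$ is not moved by $\tilde E$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E=\tau_\beta(\gamma)$ with $\gamma\in[L,L]$. Given finitely many non-zero homomorphisms $L\to\Z$, some element of $L$ lies in none of their kernels. So we can choose $a\in L$ such that
\begin{equation}\label{generic}
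\ell_{u,y}(a)\neq\ell_{u,z}(a)\quad\mbox{whenever $u$ separates $y$ from $z$.}
\end{equation}
Let $m$ be a prime which exceeds all the numbers $|\ell_{v,y}(a)-\ell_{v,z}(a)|$, and which is large enough for Lemma \ref{lift} to apply to $n_v(\gamma)$, $\beta$ and $x$. (We have $x\notin\st(v)$ by \eqref{moved}.) Let $\Delta_m$ be the cover along $v$. The homomorphism $\tilde\rho=\res\circ n_v\circ\rho$ is defined on a finite-index subgroup $\tilde K$ of $K$. The group $\tilde L=\tilde\rho(\Lambda\cap\tilde K)$ contains
\[
\tilde\gamma=\res(n_v(\gamma))\qquad\mbox{and}\qquad\tilde a=\res(n_v(a)^m).
\]
By Lemma \ref{lift}, $\tilde\gamma\in J_j\setminus J_{j+1}$ with $j\leq k-\beta_v<k$.

\medskip

\textit{Step 1: proof of (1).} Let $\tilde E=\tau_{\tilde\beta}(\tilde\gamma)$ be any non-zero component of $\tau_j(\tilde\gamma)$, and let $z$ be a vertex which it moves. Then $z\neq s$ and $\tilde\beta_s=0$. Let $Y$ be the set of vertices of $\Delta$ which have a lift in $\supp\tilde\beta\cup\{z\}$. We claim that $v$ splits $Y$.

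Suppose not. Let $\chi=\ell_{v,y}$ for some $y\in Y\setminus\st(v)$, or $\chi=0$ if there is no such $y$. Let $\Delta'$ be the full subgraph on $Y\cup\{v\}$, and let $\pi:H_v(\Delta)\to H_v(\Delta')$ be induced by the retraction. Since $\iota_v$ is central in $H_v(\Delta')$, the map
\[
\theta(\varphi)=\iota_v^{-\chi(\varphi)}\pi(\varphi)
\]
is a homomorphism $H_v(\Delta)\to H_v(\Delta')$. All the linking numbers $\ell_{v,y}$ of $\Delta'$ vanish on $\theta(n_v(L))$. So $\res\circ\theta\circ n_v\circ\rho$ is defined on a finite-index subgroup of $K$ which contains the whole of $\Lambda\cap K$. The element $\res(\theta(n_v(\gamma)))$ therefore lies in the commutator subgroup of the image of $\Lambda\cap K$. As $\chi(n_v(\gamma))=0$, this element is the automorphism induced by $\tilde\gamma$ on the retract $G_{\Delta'_m}$ of $G_{\Delta_m}$. The retraction preserves $\tilde E(X_z)$, so this automorphism is not in $J_{j+1}$. We have found a model of depth at most $j<k$. This contradiction proves the claim.

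By Lemma \ref{linking}(a) and \eqref{normal}, we have $\ell_{s,y_i}(\tilde a)=\ell_{v,y}(a)$. The claim, \eqref{generic} and Lemma \ref{commute} now show that $[D_s(\tilde a),\tilde E]$ moves $z$. By \eqref{bracket} and Lemma \ref{lift}(b),
\begin{equation}\label{newlead}
\tau_{\tilde\beta+\eps_s}([\tilde a,\tilde\gamma])=[D_s(\tilde a),\tilde E]\neq0.
\end{equation}
So $\tilde\rho$ gives a model of depth at most $j+1\leq k-\beta_v+1$. By minimality, $\beta_v=1$, $j=k-1$, and this model is minimal. Applying the claim to the component provided by Lemma \ref{lift}(a), we see that $v$ splits $B\cup\{x\}$. This proves (1).

Part (1) is now known for all minimal models. By \eqref{moved}, it implies that \textit{the multidegree of a leading component has all its entries at most $1$}.

\medskip

\textit{Step 2: the flat pair.} Equation \eqref{newlead} holds for every non-zero component of $\tau_{k-1}(\tilde\gamma)$. Hence the multidegrees of all these components have entries at most $1$. From now on, $\tilde E=\tau_{\tilde\beta}(\tilde\gamma)$ is the component provided by Lemma \ref{lift}(a). It moves a lift of $x$, and $\tilde B=\supp\tilde\beta$ consists of one lift $\tilde y$ of each $y\in B\setminus\{v\}$. We have $s\notin\tilde B$ and $\tilde E(X_s)=0$, and \eqref{newlead} gives (F1).

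To check (F2), let $t\in\tilde B$, $b\in\tilde L$ and $D=D_t(b)$. The multidegree $\alpha=\tilde\beta+\eps_t$ has $\alpha_t=2$, so $\tau_\alpha([b,\tilde\gamma])=0$. For the same reason, $\tau_{\alpha-\eps_{t'}}(\tilde\gamma)=0$ for $t'\neq t$. So \eqref{bracket} gives $[D,\tilde E]=0$. Writing $\tilde E^t=\tilde E-\ad(W)$, we get $[D,\tilde E^t]=-\ad(D(W))$. The left side kills $X_t$. The element $D(W)$ has multidegree $\alpha$, and $\tilde B\not\subset\st(t)$ because $k-1\geq2$. So $D(W)=0$ by \eqref{central}, and $[D,\tilde E^t]=0$.

By Lemma \ref{commute}, the function $y\mapsto\ell_{t,y}(b)$ is constant on $(\tilde B\cup\{z\})\setminus\st(t)$ for each $z\in M_t(\tilde E)$. Since $\tilde B\setminus\st(t)$ is not empty, it is constant on $(\tilde B\cup M_t(\tilde E))\setminus\st(t)$. This is (F2). Thus $(\tilde E,s)$ is a flat pair. Property (3)(i) follows from Lemma \ref{linking}(a) and \eqref{normal}.

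\medskip

\textit{Step 3: proof of (2) and (3)(ii).} Let $u\in B$ be separated from $x$ by $v$. Then $\st(\tilde u)$ contains neither $s$ nor any lift of $x$. Write $\tilde E^{\tilde u}=\tilde E-\ad(W)$.

Some lift $x'$ of $x$ lies in $M_{\tilde u}(\tilde E)$. If $W=0$, take a lift moved by $\tilde E$. If $W\neq0$, take a lift which is not moved by $\tilde E$, using Lemma \ref{lift}(c); then $\tilde E^{\tilde u}(X_{x'})=-[W,X_{x'}]\neq0$ by \eqref{central}. By \eqref{generic} and the choice of $m$, Lemma \ref{linking}(b) applies to $n_v(a)$. Together with \eqref{normal}, it gives
\begin{equation}\label{value}
\ell_{\tilde u,x'}(\tilde a)=\ell_{u,x}(a)-\ell_{u,v}(a).
\end{equation}

Suppose that $v$ also separates $u$ from $y\in B$. In the same way,
\[
\ell_{\tilde u,\tilde y}(\tilde a)=\ell_{u,y}(a)-\ell_{u,v}(a).
\]
By (F2), $\tilde u$ does not separate $x'$ from $\tilde y$. So $\ell_{u,x}(a)=\ell_{u,y}(a)$, and \eqref{generic} gives (2).

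Suppose instead that $u$ separates $x$ from $v$. Then \eqref{value} is non-zero, whereas $\ell_{\tilde u,s}(\tilde a)=0$ because $\tilde a$ fixes $s$. By (F2), $s\notin M_{\tilde u}(\tilde E)$. This means that $[W,X_s]=0$. Since $\tilde u\in\tilde B\setminus\st(s)$, it follows from \eqref{central} that $W=0$. So $\tilde E$ does not move $\tilde u$, which proves (3)(ii).
\end{proof}

\begin{lemma}\label{flat}
Let $(E,c)$ be a flat pair, and let $B$ be the support of the multidegree of $E$. Then $E$ moves some vertex of $B$. If $c$ does not split $B$, then $E$ moves every vertex of $B$.
\end{lemma}

\begin{proof}
Let $E'=[D_c(a),E]$ be a leading component, as in (F1). The support of its multidegree is $B\cup\{c\}$. Let $x$ be moved by $E'$. By Lemma \ref{commute}, $E$ moves $x$, and
\begin{equation}\label{splits}
\mbox{$c$ splits $B\cup\{x\}$.}
\end{equation}

Suppose that $v\in B$ is not moved by $E$. By Lemma \ref{commute}, it is not moved by $E'$ either. So $E^v=E$ and $(E')^v=E'$, and $x$ lies in both $M_v(E)$ and $M_v(E')$. By Lemma \ref{descent}(1), $v$ splits $B\cup\{c,x\}$. By (F2), it does not split $B\cup\{x\}$. Hence $v$ separates $c$ from every vertex of $(B\cup\{x\})\setminus\st(v)$, and this set contains $x$ by \eqref{moved}. In particular this set is disjoint from $\st(c)$. Lemma \ref{descent}(2), applied to $E'$ with $u=c$, gives
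\begin{equation}\label{equal}
\ell_{c,y}=\ell_{c,x}\ \mbox{ on $L$,}\quad\mbox{for all $y\in B\setminus\st(v)$.}
\end{equation}

By Lemma \ref{components}(b), every $y\in B$ lies outside $\st(v)$ for some $v\in B$. So if no vertex of $B$ is moved by $E$, then \eqref{equal} holds for all $y\in B$, contrary to \eqref{splits}. If $c$ does not split $B$, then \eqref{equal} for a single $v$ already contradicts \eqref{splits}, because $B\setminus\st(v)$ is not empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
By Lemma \ref{two}, it suffices to derive a contradiction from $k\geq3$. By Lemma \ref{descent}(3), some minimal model has a flat pair $(E,c)$. Let $B$ be the support of the multidegree of $E$, and let $E'=[D_c(a),E]$ be a leading component. By Lemma \ref{flat}, $E$ moves some $v\in B$. Thus $E^v=E-\ad(W)$ with $W\neq0$.

We have $v\notin\st(c)$. Otherwise Lemma \ref{components}(c) would give $B\subset\st(c)$, and Lemma \ref{commute} would give $E'=0$. Hence $E^v(X_c)=-[W,X_c]\neq0$, that is, $c\in M_v(E)$. By (F2),
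\begin{equation}\label{nosplit}
\mbox{$v$ does not split $B\cup\{c\}\cup M_v(E)$.}
\end{equation}
Choose $x\in M_v(E')$. By Lemma \ref{descent}(1), $v$ splits $B\cup\{c,x\}$. So $x\notin M_v(E)$, and $v$ separates $x$ from $c$.

Next we show that $c$ separates $x$ from $v$. Consider the weight $\lambda(y)=\ell_{c,y}(a)-\ell_{c,v}(a)$ at $c$. The derivation $D_\lambda$ kills $X_v$. It differs from $D_c(a)$ by a multiple of $\ad(X_c)$, which commutes with $E$. So
\[
[D_\lambda,E^v]=E'-\ad(D_\lambda(W)).
\]
The left side kills $X_v$, so it equals $(E')^v$. Since $E^v(X_x)=0$, we obtain
\[
0\neq(E')^v(X_x)=-\lambda(x)\,E^v([X_c,X_x]).
\]
Thus $\lambda(x)\neq0$, as required.

Now apply Lemma \ref{descent}(3) to $E'$, $v$ and $x$. It yields a flat pair $(\tilde E,s)$ in another minimal model. By \eqref{nosplit} and (3)(i), $s$ does not split $\tilde B$. By (3)(ii) with $u=c$, some vertex of $\tilde B$ is not moved by $\tilde E$. This contradicts Lemma \ref{flat}.
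\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f:K\to F_2$ be given by Theorem \ref{free}, and choose $a,b\in\Lambda\cap K$ whose images do not commute. These images form a basis of a free subgroup $P$ of $F_2$, so $f$ maps $\langle a,b\rangle$ isomorphically onto $P$. By M.~Hall's theorem \cite{Hall}, $P$ is a free factor, and hence a retract, of a finite-index subgroup $Q$ of $F_2$. The composite
\[
f^{-1}(Q)\longrightarrow Q\longrightarrow P\cong\langle a,b\rangle
\]
is a retraction defined on a finite-index subgroup of $H(\Gamma)$. Its restriction to $\Lambda\cap f^{-1}(Q)$ is onto, so $\Lambda$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The conclusion of Theorem \ref{main} passes from $H(\Gamma)$ to any of its subgroups. For (1), it therefore suffices to embed $H(\Gamma)/\Inn(G_\Gamma)$ in $H(\Gamma)$. Let $C=\{v_1,\dots,v_r\}$ be a maximal clique, and let $H_C$ be the subgroup of $H(\Gamma)$ fixing each $v_i$. Suppose that $\varphi\in H(\Gamma)$ fixes $v_1,\dots,v_{i-1}$, and let $Y$ be the intersection of their stars. Then $\varphi(v_i)\in G_Y$, and applying $\pi_Y$ shows that $\varphi(v_i)$ is conjugate to $v_i$ in $G_Y$. So, after composition with an inner automorphism, $\varphi$ fixes $v_1,\dots,v_i$. By induction, $H_C$ maps onto $H(\Gamma)/\Inn(G_\Gamma)$.

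The centralizer of $C$ is $G_C$, so the kernel of this map is the abelian group generated by the $\iota_v$ with $v\in C$ non-central. For each such $v$, choose $y_v\notin\st(v)$. We have $\ell_{v,y_v}(\iota_v)=1$, and $\ell_{v,y_v}(\iota_u)=0$ for $u\neq v$. Hence the common kernel of the $\ell_{v,y_v}$ in $H_C$ maps isomorphically onto $H(\Gamma)/\Inn(G_\Gamma)$.

For (2), the inversions and symmetries generate a finite group which normalizes $H(\Gamma)$. If there are no transvections, then $H(\Gamma)$ has finite index in $\Aut(G_\Gamma)$ by \cite{L}. A group with a large finite-index subgroup is large, so the assertion follows from Theorem \ref{main} and (1).

For (3), the loop braid group is the group of automorphisms of $F_n$ which permute the conjugacy classes of the basis elements. It contains $H(\Gamma)$ with finite index, where $\Gamma$ has $n$ vertices and no edges.
\end{proof}

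\begin{remark}
In Theorem \ref{free} one cannot in general take $K=H(\Gamma)$. Let $\Gamma$ have $n\geq4$ vertices and no edges. Then $H(\Gamma)$ is not residually free, because the pure braid group is not \cite{CFR}. So the intersection of the kernels of all homomorphisms from $H(\Gamma)$ to free groups is a non-trivial normal subgroup. It meets $\Inn(F_n)$ in a non-trivial normal subgroup, and is therefore non-abelian. Our argument leaves open whether every non-abelian subgroup of $H(\Gamma)$ itself maps onto $F_2$, by a homomorphism which need not extend to $H(\Gamma)$.
\end{remark}

\end{document}
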